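\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{state}{Theorem}

\def\a{\alpha}
\def\b{\beta}
\def\l{\lambda}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\TT{\mathbb T}
\def\H{\mathcal H}
\def\h{\mathfrak h}
\def\g{\mathfrak g}
\def\gd{\check{\mathfrak g}}
\def\Gd{\check G}
\def\Td{\check T}
\def\ee{\mathsf e}
\def\hght{{\rm ht}}
\def\Hom{{\rm Hom}}
\def\Ad{{\rm Ad}\,}
\def\Gr{{\rm Gr}}
\def\IC{{\rm IC}}
\def\gr{{\rm gr}}
\def\mc{{\rm mc}}
\def\loc{{\rm loc}}
\def\ch{{\rm ch}}
\def\Spr{{\rm Spr}}

\begin{document}
\title{Generalized exponents with two parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the pairing of the Cherednik kernel with the character of any small representation, keeping both parameters of the kernel. The answer is the bigraded multiplicity of the zero weight space in the tensor product of the exterior algebra and the coinvariant algebra of the Weyl group. The proof is the same in all types and yields a uniform proof of Reeder's conjecture. For arbitrary highest weights we give an explicit common denominator for these pairings and for the Fourier coefficients of the kernel.
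\end{abstract}
\maketitle

\section*{Introduction}

Let $\g$ be a complex simple Lie algebra of rank $n$, with adjoint group $G$, Cartan subalgebra $\h$, Weyl group $W$ and exponents $e_1,\dots,e_n$. Kostant \cite{kostant} showed that the polynomial ring on $\g$ is the tensor product of its invariants and the space $\H$ of harmonic polynomials. The generalized exponents of an irreducible representation $V_\l$ of $G$ are the degrees in which it occurs in $\H$. They are recorded by
$$
E(V_\l)=\sum_k\dim\Hom_G(V_\l,\H^k)\,t^k .
$$
For the adjoint representation they are the $e_i$, which the rule of Shapiro and Steinberg reads off from the heights of the roots.

Ion \cite{ion} studied $E(V_\l)$ as the value at $q=0$ of the rational function
$$
E(V_\l;q,t)=\sum_\gamma m_{\l\gamma}\,c_\gamma(q,t).
$$
Here the $m_{\l\gamma}$ are the weight multiplicities of $V_\l$ and the $c_\gamma(q,t)$ are the Fourier coefficients of the Cherednik kernel. He computed $c_\gamma(q,t)$ for roots, as had Bazlov \cite{bazlov}, and for sums of two orthogonal short roots. His main theorem is the resulting height rule for $E(V_\l)$ when $\l$ is such a sum.

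These representations are \emph{small}, which means that twice a root is never a weight. Ion later found $c_\gamma(0,t)$ for all small weights, type by type \cite{ion1,ion2}. Broer \cite{broer} had proved that for small $\l$ the polynomial $E(V_\l)$ is the graded multiplicity of the zero weight space $V_\l^0$ in the space $\H_W$ of $W$--harmonic polynomials on $\h$. In the classical types there are now positive combinatorial formulas for more general $\l$; see \cite{LL,CKL,GILL}. All these results concern the line $q=0$.

Less is known away from that line. Stembridge treated the small representations in type $A$ \cite{stem87} and gave recurrences valid in every type \cite{stem05}. On the curve $t=q^2$ the function $E(V_\l;q,t)$ encodes the graded multiplicity of $V_\l$ in $\Lambda\g$. Reeder \cite{reeder} conjectured its value for small $\l$. Di Trani \cite{DT1,DT2} completed the verification of this conjecture case by case, with the help of a computer.

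Our aim is to determine $E(V_\l;q,t)$ for every small $\l$, with $q$ and $t$ independent. For a representation $U$ of $W$ put
$$
F(U;q,t)=\sum_{p,k}\dim\Hom_W(U,\Lambda^p\h\otimes\H_W^k)\,(-q)^pt^k .
$$

\begin{state}\label{main}
If $V_\l$ is small, then
$$
E(V_\l;q,t)=\frac{F(V_\l^0;q,t)}{\prod_{i=1}^n(1-qt^{e_i})} .
$$
\end{state}

The hypothesis cannot be weakened: by Broer's theorem the identity fails at $q=0$ whenever $V_\l$ is not small. One part of the statement does extend to all weights. For $\gamma$ in the root lattice, let $m(\gamma)$ be the largest integer $m\geq0$ such that the convex hull of $W\gamma$ contains $m$ times a root. Thus $V_\l$ is small exactly when $m(\l)\leq1$.

\begin{state}\label{poles}
Let $\Pi_m=\prod_{j=1}^m\prod_{i=1}^n(1-q^jt^{e_i})$. For every dominant $\l$ and every $\gamma$ in the root lattice,
$$
\Pi_{m(\l)}\,E(V_\l;q,t)\in\Z[q,t],\qquad \Pi_{m(\gamma)}\,c_\gamma(q,t)\in\Z[q,t].
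$$
\end{state}

Theorem \ref{main} specializes to Broer's formula at $q=0$ and to Reeder's conjecture at $t=q^2$. We recall that Stembridge proposed an identity of this form, as a ``$(q,t)$--coinvariant conjecture'' connected with \cite{stem05}. We have no written reference for this, and we claim only the proof. As far as we know, the identity was previously established only in special cases such as those above. The factors in Theorem \ref{poles} are familiar from Macdonald's constant term; the point is that only those with $j\leq m(\l)$ are needed. The theorem also explains a coincidence noticed in \cite{ion} (Corollary \ref{ioncor}). We do not obtain a new combinatorial rule at $q=0$, and for $\l$ not small we do not determine the numerator.

The proof expresses $E(V_\l;q,t)$ through one coefficient of a Macdonald operator, and that coefficient through the Hodge filtration of an intersection complex on the affine Grassmannian. For small $\l$, a theorem of Achar, Henderson and Riche \cite{AH,AHR} moves the problem to the nilpotent cone. A Fourier transform then reduces it to differential forms on $\h$. The link between Demazure--Lusztig operators and motivic Chern classes is due to Aluffi, Mihalcea, Sch\"urmann and Su \cite{AMSS}; see \cite{SXZ} for the affine case. Related uses of Hodge filtrations appear in work of Ginzburg \cite{ginzburg} on Springer theory and of Liang \cite{liang} on the affine Grassmannian.

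\section{Preliminaries}

\subsection{}
Let $R\supset R^+$ be the roots and the positive roots of $\g$, and let $Q\supset Q_+$ be the root lattice and its dominant elements. We write $R^\vee$, $Q^\vee$, $Q^\vee_+$ for the dual objects and $P^\vee$ for the coweight lattice. The half sums of the positive roots and of the positive coroots are $\rho$ and $\rho^\vee$, and $\hght(\gamma)=(\gamma,\rho^\vee)$. The longest element of $W$ is $w_0$, the character of $V_\l$ is $\chi_\l$, and $r=\dim\g$.

Since $S(\h^*)=S(\h^*)^W\otimes\H_W$, we have
\begin{equation}\label{molien}
F(U;q,t)=\prod_{i=1}^n(1-t^{e_i+1})\sum_p(-q)^p\,{\rm Hilb}\big(\Hom_W(U,S(\h^*)\otimes\Lambda^p\h^*);t\big),
\end{equation}
where $t$ records the polynomial degree.

\subsection{}
Let $\Gd$ be the adjoint group with root system $R^\vee$, with Lie algebra $\gd$ and maximal torus $\Td$. We write $x^\nu$ for the characters of $\Td$. The point $t^\rho\in\Td$ is defined by $x^\nu=t^{(\rho,\nu)}$, and $q^b$ is defined likewise for $b\in Q$. The exponents of $\gd$ are again the $e_i$. By Kostant's theory of the principal three dimensional subalgebra,
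\begin{equation}\label{principal}
\det(1-s\,\Ad t^\rho)=\prod_{i=1}^n\prod_{k=-e_i}^{e_i}(1-st^k).
\end{equation}
Moreover, if $\ee$ is a regular nilpotent element on which $t^\rho$ acts by $t$, then $t^\rho$ acts on the centralizer $\gd^\ee$ with eigenvalues $t^{e_1},\dots,t^{e_n}$.

\section{The Cherednik kernel}

\subsection{}
Denote by $[f]$ the constant term of a function on the maximal compact torus of $G$. For small $q$ and $t$ set
$$
\nabla=\prod_{\a\in R}\prod_{i\geq0}\frac{1-q^ie^\a}{1-tq^ie^\a},\qquad
K=\nabla\prod_{\a\in R^+}\frac{1-te^{-\a}}{1-e^{-\a}} .
$$
The Macdonald kernel is $\Delta=\nabla/[\nabla]$ and the Cherednik kernel is $C=K/[K]$. The Fourier coefficients of the latter are $c_\gamma(q,t)=[e^{-\gamma}C]$.

\begin{Lm}\label{sym}
We have $E(V_\l;q,t)=[\chi_\l\Delta]$. Each $c_\gamma(q,t)$ lies in $\Z[t][[q]]$ and is a $\Q(t)$--linear combination of functions $E(V_\mu;q,t)$ with $m(\mu)\leq m(\gamma)$.
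\end{Lm}
\begin{proof}
Let $W(t)$ be the Poincar\'e polynomial of $W$, and put
$$
{\rm Sym}(f)=\frac1{W(t)}\sum_{w\in W}w\Big(f\prod_{\a\in R^+}\frac{1-te^{-\a}}{1-e^{-\a}}\Big).
$$
This is the symmetrizer of the finite Hecke algebra, acting through Demazure--Lusztig operators \cite[\S5.5]{macbook}. It fixes invariant $f$, and the exponents occurring in ${\rm Sym}(e^{-\gamma})$ lie in the convex hull of $-W\gamma$. Averaging over $W$ gives $[fC]=[{\rm Sym}(f)\Delta]$. Since $\Delta$ is unchanged by $e^\a\mapsto e^{-\a}$, the first and last claims follow.

Finally, $K$ is $\prod_{\a\in R^+}(1-e^\a)/(1-te^\a)$ times a series in $1+q\Z[t][Q][[q]]$. The first factor has Fourier coefficients in $\Z[t]$ and constant term $1$. Hence $c_\gamma\in\Z[t][[q]]$.
\end{proof}

\subsection{}
We now pass to the dual root system and call the Hecke parameter $y$. For an affine root $a=\b+k\delta$, with $\b\in R^\vee$ and $k\in\Z$, put
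$$
x^a=q^kx^\b,\qquad \phi(a)=\frac{1-yx^a}{1-x^a},\qquad\text{so that}\quad \phi(a)+\phi(-a)=1+y .
$$
The affine simple roots are $a_0,\dots,a_n$, with reflections $s_0,\dots,s_n$. The affine Weyl group $Q\rtimes W$ acts on rational functions of $q$, $y$ and the $x^\nu$, $\nu\in P^\vee$. The translation $\tau_b$ acts by $(\tau_bf)(x)=f(q^bx)$. Let $\mathcal A$ be the resulting skew group algebra.

The elements $T_i=T_i(y)=y+\phi(a_i)(s_i-1)$ of $\mathcal A$ generate a copy of the affine Hecke algebra over $\Z[y^{\pm1}]$. We put
$$
C_i=1+T_i=\phi(-a_i)+\phi(a_i)s_i .
$$
The commuting Bernstein elements $Y^b$, $b\in Q$, are determined by $Y^b=y^{-\hght(b)}T_{\tau_b}$ for $b\in Q_+$. The element $z_\l=z_\l(y)=\chi_\l(Y)$ is central.

For $\xi=\sum\xi_{b,w}\tau_bw\in\mathcal A$, let $\xi^\natural=\sum\xi_{b,w}\tau_b$. This is the difference operator that agrees with $\xi$ on $W$--invariant functions. A difference operator is determined by its values on invariant Laurent polynomials, because for generic $x$ the points $q^bx$ lie in distinct $W$--orbits. Write
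$$
z_\l^\natural=\sum_{b\in Q}A_{\l,b}(x;q,y)\,\tau_b,\qquad A_\l=A_{\l,0}.
$$

Let $P_\mu$ and $P_\nu^\vee$ be the Macdonald polynomials with parameters $(q,y)$ for $R$ and for $R^\vee$. In particular $P_0=1$, and $[P_\mu\Delta(q,y)]=0$ for $\mu\neq0$. We use three results of Cherednik \cite{ch1,ch2}; see \cite[\S\S5.3, 5.8]{macbook}. For dominant $\mu$ and $\nu$,
\begin{align}
z_\l P_\nu^\vee&=\chi_\l(q^\nu y^{\rho^\vee})\,P^\vee_\nu,\label{eigen}\\
P^\vee_\nu(q^\mu y^\rho)/P^\vee_\nu(y^\rho)&=P_\mu(q^\nu y^{\rho^\vee})/P_\mu(y^{\rho^\vee}),\label{duality}\\
z_\l\big(\omega\,P_\nu^\vee(x;q,qy)\big)&=\chi_\l\big(q^\nu(qy)^{\rho^\vee}\big)\,\omega\,P_\nu^\vee(x;q,qy),\label{shift}
\end{align}
where $\omega=x^{-\rho^\vee}\prod_{\a\in R^+}(1-yx^{\a^\vee})$. Other conventions for $Y^b$ replace $\l$ by $-w_0\l$, which affects neither of our theorems. By \eqref{eigen} the operator $z_\l^\natural$ is $W$--invariant, and hence so is the function $A_\l$.

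\subsection{}
Multiplying out gives the usual alcove walk expansion
\begin{equation}\label{walk}
C_{i_1}\cdots C_{i_k}=\sum\ \prod_{j=1}^k\phi(-v_ja_{i_j})\ v_k .
\end{equation}
The sum runs over sequences $v_0=1,v_1,\dots,v_k$ with $v_j\in\{v_{j-1},v_{j-1}s_{i_j}\}$. The next statement is the constant term of the Pieri rule for Macdonald polynomials.

\begin{Prop}\label{pieri}
For every $\l\in Q_+$ we have $E(V_\l;q,t)=A_\l(t^\rho;q,t)$.
\end{Prop}
\begin{proof}
Specialize to $y=t$ and $x=t^{-\rho}$. No denominator in \eqref{walk} vanishes.

Call $v$ \emph{good} if $v^{-1}\b>0$ for all positive $\b\in R^\vee$. The identity is good. Suppose $v_{j-1}$ is good and $v_j$ is not. Then $v_{j-1}a_{i_j}=-v_ja_{i_j}$ is a positive root $\b\in R^\vee$. This root is simple, since otherwise $a_{i_j}$ would be a sum of two positive affine roots. Therefore $\phi(\b)=0$ at our point, and only good $v_k$ contribute to \eqref{walk}. If $\tau_bw$ is good, then $(b,\b)\leq0$ for all $\b>0$.

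Now $z_\l$ is a $\Z[y^{\pm1}]$--combination of products of the $C_i$. Hence $A_{\l,b}(t^{-\rho})=0$ unless $w_0b$ is dominant. Evaluate \eqref{eigen} at $t^{-\rho}=w_0t^\rho$ and apply \eqref{duality}. We find that
$$
\chi_\l=\sum_{\mu\in Q_+}A_{\l,w_0\mu}(t^{-\rho})\,P_\mu/P_\mu(t^{\rho^\vee})
$$
holds at the points $q^\nu t^{\rho^\vee}$, $\nu\in Q^\vee_+$. These points are Zariski dense, so the equality holds identically. Multiplying by $\Delta$ and taking constant terms gives $[\chi_\l\Delta]=A_\l(t^{-\rho})=A_\l(t^\rho)$.
\end{proof}

\subsection{}
The following symmetry is well known for the Macdonald operators of lowest order. We need it for every $\l$.

\begin{Prop}\label{gauge}
We have $A_\l(x;q,y)=A_\l(x;q,q/y)$.
\end{Prop}
\begin{proof}
For $v\in Q\rtimes W$ put
$$
u_v=\prod_{a>0,\ v^{-1}a<0}\big(-\phi(a)/\phi(-a)\big).
$$
The factor attached to $-a$ is the inverse of the factor attached to $a$, so $u_{vv'}=u_v\cdot v(u_{v'})$. Hence there is an automorphism $\iota$ of $\mathcal A$ that fixes the rational functions and sends $v$ to $u_vv$.

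A direct computation gives $-yT_i(y^{-1})=-\phi(-a_i)s_i+y-\phi(a_i)$, and $\iota$ sends this element to $T_i(y)$. For $b\in Q_+$ the length of $\tau_b$ is the even number $2\hght(b)$. It follows that $\iota(z_\l(y^{-1}))=z_\l(y)$.

For $1\leq i\leq n$ we have $s_i(\omega)=-\omega\,\phi(-a_i)/\phi(a_i)$. Thus $\omega^{-1}\iota(w)\omega=w$ for $w\in W$. Also $\omega^{-1}\iota(\tau_b)\omega$ is a function times $\tau_b$. Therefore $\xi^\natural$ and $(\omega^{-1}\iota(\xi)\omega)^\natural$ have the same coefficient of $\tau_0$, for every $\xi\in\mathcal A$.

Take $\xi=z_\l(y^{-1})$. By \eqref{eigen} and \eqref{shift} we have $(\omega^{-1}z_\l(y)\omega)^\natural=z_\l(qy)^\natural$. We conclude that $A_\l(x;q,y^{-1})=A_\l(x;q,qy)$, which is the claim.
\end{proof}

\section{Hodge modules and the affine Grassmannian}

\subsection{}
We recall what we need from Saito's theory \cite{saito1,saito2}; see also \cite{BSY}. Let a connected group $H$ act on a smooth variety $X$, and let $Z$ be a closed irreducible stable subvariety. Let $L$ be an equivariant rational local system with finite monodromy on a smooth dense open subset of $Z$. We give $L$ the Hodge type $(0,0)$. Then $\IC(Z,L)$ is a pure Hodge module of weight $\dim Z$, and its underlying filtered left $\mathcal D$--module is equivariant. We omit $L$ when it is trivial.

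For a direct sum $M$ of Tate twists of such modules, supported on $Z$, put
$$
\mc(M)=\sum_py^p\,[\gr^F_{-p}{\rm DR}(M)]\in K^H(Z)[y^{\pm1}],
$$
where $K^H$ is the Grothendieck group of equivariant coherent sheaves. This class does not depend on $X$ and commutes with restriction to open sets. It has the following properties.

\begin{enumerate}
\item[(H1)] We have $\mc(M(-a))=y^a\mc(M)$. If $Z$ is smooth, then
$$\mc(\IC(Z))=(-1)^{\dim Z}\sum_p(-y)^p[\Omega_Z^p].$$
\item[(H2)] If $f$ is equivariant and projective on $Z$, then $f_*\mc(M)=\sum_j(-1)^j\mc(\mathcal H^jf_*M)$. This follows from Saito's strictness theorem and the commutation of $\gr\,{\rm DR}$ with $f_*$. Both are natural, so they respect the action of $H$ and of finite groups of automorphisms over the target.
\item[(H3)] The sheaf $\gr M$ on $T^*X$ is coherent, and its support is the characteristic variety of $M$. Give $\gr_pM$ the weight $y^{-p}$. Then
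$$\mc(M)=(-1)^{\dim X}\sum_k(-y)^k[\Omega^k_X]\cdot\sum_py^{-p}[\gr_pM].$$
Up to a unit, this is the derived restriction of $\gr M$ to the zero section.
\end{enumerate}

Suppose $H$ is a torus with finitely many fixed points on $Z$. By the localization theorem, a class on $Z$ is uniquely a combination of the classes of the fixed points, with rational functions as coefficients. We write $\loc_p(M)$ for the coefficient of $p$ in $\mc(M)$. Under proper maps the coefficients add up along the fibres. If $Z$ is affine and a one parameter subgroup contracts it to $p$, then the coefficient of $p$ in the class of a sheaf is the character of its global sections, viewed as a Hilbert series.

\subsection{}
Let $\Gr$ be the neutral component of $\Gd((z))/\Gd[[z]]$, with base point $o$. The torus $\TT=\Td\times\C^*$ acts on $\Gr$, the second factor by loop rotation. Its fixed points are the $z^bo$, $b\in Q$. We choose coordinates $(x,q)$ on $\TT$ so that it acts by $x^{-a}$ on the root subgroup of the affine root $a$. In particular, $z^{-j}\gd$ has character $q^j\,{\rm tr}\,\Ad x$.

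For $\l\in Q_+$ the $\Gd[[z]]$--orbit $\Gr^\l$ of $z^\l o$ has dimension $2\hght(\l)$. Its closure is the union of the $\Gr^\mu$ for the dominant weights $\mu$ of $V_\l$. Let $\IC_\l=\IC(\overline{\Gr^\l})$.

\begin{Thm}\label{hodge}
For every $\l\in Q_+$,
$$
E(V_\l;q,t)=y^{-\hght(\l)}\,\loc_o(\IC_\l)\Big|_{x=t^\rho,\ y=q/t}.
$$
\end{Thm}
\begin{proof}
By Propositions \ref{pieri} and \ref{gauge}, it suffices to prove that $A_\l=y^{-\hght(\l)}\loc_o(\IC_\l)$.

Let $f:B\to\Gr$ be the Bott--Samelson variety of a word $(i_1,\dots,i_k)$. Its fixed points are the sequences in \eqref{walk}. Such a point maps to $v_ko$, and its cotangent weights are the $x^{-v_ja_{i_j}}$. Hence the local terms of $f_*\sum_p(-y)^p[\Omega_B^p]$ are the coefficients of $(C_{i_1}\cdots C_{i_k})^\natural$.

The Schubert varieties $Z_w\subset\Gr$ are indexed by the elements $w$ that are shortest in $wW$. By the decomposition theorem,
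$$
f_*\Q_B\cong\bigoplus_w\IC(Z_w)[-\dim Z_w]\otimes H_w .
$$
The graded Hodge structure $H_w$ is a summand of $H^*(B)$. It therefore vanishes in odd degrees and has type $(a,a)$ in degree $2a$.

Consider the module of the affine Hecke algebra induced from the character $T_i\mapsto y$, $1\leq i\leq n$. Let $\underline C_w=T_w\otimes1+\cdots$ be its Kazhdan--Lusztig basis. The polynomial $\sum_a\dim H_w^{2a}\,y^a$ is the coefficient of $\underline C_w$ in $C_{i_1}\cdots C_{i_k}\otimes1$ \cite{KL,deodhar}. The map $\natural$ is well defined on this module. Applying (H1) and (H2) to a reduced word for $w$, and using induction on the length of $w$, we obtain
$$
\underline C_w^\natural=(-1)^{\dim Z_w}\sum_b\loc_{z^bo}(\IC(Z_w))\,\tau_b .
$$
For $Z_w=\overline{\Gr^\l}$, Lusztig's theorem \cite{lusztig} says that $\underline C_w=y^{\hght(\l)}z_\l\otimes1$. Comparing the coefficients of $\tau_0$ finishes the proof.
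\end{proof}

\subsection{}
Let $\Gd_-$ be the kernel of the map $\Gd[z^{-1}]\to\Gd$ given by $z^{-1}\mapsto0$. We identify it with the open subset $\Gd_-o$ of $\Gr$. The variety $X_\l=\overline{\Gr^\l}\cap\Gd_-$ is affine, and loop rotation contracts it to $o$. For $g\in\Gd_-$ write $\log g=\sum_{j\geq1}\pi_j(g)z^{-j}$ as a formal series. The map $\pi=\pi_1:\Gd_-\to\gd$ is a homomorphism. For small $\l$ the next lemma is part of \cite[Theorem 1.1]{AH}.

\begin{Lm}\label{finite}
For $m\geq m(\l)$ the map $(\pi_1,\dots,\pi_m):X_\l\to\gd^m$ is finite. If $V_\l$ is small, then $\pi(X_\l)$ consists of nilpotent elements.
\end{Lm}
\begin{proof}
The coordinate rings are positively graded, so it is enough to show that the fibre over $0$ is $\{o\}$. Suppose it is not. The quotient by loop rotation of the punctured fibre is projective, so it has a $\Td$--fixed point. The fibre thus contains some $g\neq o$ whose $\TT$--orbit is one dimensional.

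The weights $\b-j\delta$ occurring in $\log g$, with $\b\in R^\vee\cup\{0\}$, are then proportional. They cannot all have $\b=0$, because $\Gd_-$ contains no nontrivial loop in $\Td$. Since $R^\vee$ is reduced, only one weight occurs. So $g=\exp(z^{-j}u)$, where $u\neq0$ is a root vector for a coroot $\a^\vee$ and $j>m$. A computation in $SL_2$ shows that $g$ lies in the $\Gd[[z]]$--orbit of $z^{j\a}o$. Hence $j\a$ is a weight of $V_\l$, which contradicts $j>m(\l)$.

Now let $V_\l$ be small, so that $\pi(X_\l)$ is closed and $\Gd$--stable. If it contained an element that is not nilpotent, it would contain a nonzero element of ${\rm Lie}\,\Td$. The finite fibre over this element would consist of $\Td$--fixed points. But $o$ is the only such point of $\Gd_-$.
\end{proof}

\section{Generalized exponents}

Throughout this section the variables are related by $q=ty$.

\subsection{}
We first bound the poles for an arbitrary highest weight.

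\begin{proof}[Proof of Theorem \ref{poles}]
By Lemma \ref{sym} it suffices to show that $\Pi_{m(\l)}E(V_\l;q,t)$ is a Laurent polynomial in $q$ and $t$.

Embed $X_\l$ equivariantly as a closed subvariety of a linear representation $X$ of $\TT$. We may assume that loop rotation contracts $X$ and that $\pi$ extends to a linear map. Let $M=\IC(X_\l)$, regarded as a module on $X$. Let $\TT'$ be the two dimensional subtorus of $\TT\times\C^*$ given by $x=t^\rho$, $y=q/t$.

Choose a regular nilpotent $\ee\in\gd$ of weight $t$ under $\TT'$. Let $\psi=(\ee,\pi(\cdot))$, using the Killing form. This linear function on $X$ has weight $q^{-1}t=y^{-1}$. Therefore $d\psi$ is a $\TT'$--equivariant section of $T^*X$.

Derived restriction along any equivariant section is inverse to the pullback isomorphism $K^{\TT'}(X)\to K^{\TT'}(T^*X)$. So in (H3) we may replace the zero section by $d\psi$. By Theorem \ref{hodge}, $E(V_\l;q,t)$ is then, up to a unit, an alternating sum of Hilbert series of coherent sheaves supported on
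$$
Z=\{g\in X_\l\ |\ (g,d\psi)\ \text{lies in the characteristic variety of}\ M\}.
$$

The complex $\IC_\l$ is smooth along the $\Gd[[z]]$--orbits, and these form a Whitney stratification. Hence the characteristic variety of $M$ lies in the union of the conormal bundles of the strata. For $g\in Z$, it follows that the derivative of $\psi$ at $g$ vanishes along every $\zeta\in\gd[[z]]$. Since $\pi$ is a homomorphism, this derivative is
$$
{\rm Res}_{z=0}\,(\ee,\Ad(g^{-1})\zeta)\,dz={\rm Res}_{z=0}\,(\Ad(g)\ee,\zeta)\,dz .
$$
Its vanishing for all $\zeta$ means that $\Ad(g)\ee\in\gd[[z]]$. As $\Ad(g)\ee\in\ee+z^{-1}\gd[z^{-1}]$, we get $\Ad(g)\ee=\ee$. Thus $\pi_j(g)\in\gd^\ee$ for all $j$.

By Lemma \ref{finite}, the set $Z$ is finite over $(\gd^\ee)^{m(\l)}$. The coordinates on this space have weights $q^{-j}t^{-e_i}$, for $1\leq j\leq m(\l)$ and $1\leq i\leq n$. Filter each of our sheaves by the powers of the ideal of $Z$. The quotients are finitely generated graded modules over the polynomial ring in these coordinates. Their Hilbert series therefore become Laurent polynomials after multiplication by $\Pi_{m(\l)}$.
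\end{proof}

\subsection{}
Regard $\gd$ as the $\TT$--module $z^{-1}\gd$, so that its linear functions have character $q^{-1}{\rm tr}\,\Ad x$. On the dual space $\gd^*$ let $\Td\times\C^*$ act so that the linear functions have character $t\,{\rm tr}\,\Ad x$. For a Hodge module $N$ on either space, equivariant for $\Gd$ and for scaling, put
$$
\ch(N)=\sum_py^{-p}\,{\rm char}\,\Gamma(\gr_pN).
$$
On $\gd^*$ the equivariant Grothendieck group is the representation ring. We denote by $\kappa(N)$ the Laurent polynomial in $x,t,y$ that corresponds to $\mc(N)$. By (H3), for $M$ on $\gd$ and $N$ on $\gd^*$,
\begin{equation}\label{chars}
\begin{aligned}
\loc_0(M)&=(-1)^r\det(1-t^{-1}\Ad x)\,\ch(M)=t^{-r}\det(1-t\,\Ad x)\,\ch(M),\\
\kappa(N)&=(-1)^r\det(1-t\,\Ad x)\det(1-q\,\Ad x)\,\ch(N).
\end{aligned}
\end{equation}

The Fourier--Laplace transform $\widehat M$ of $M$ is a $\mathcal D$--module on $\gd^*$. It has the same space of global sections as $M$, with the same action of $\Gd$. If subscripts denote eigenspaces of the Euler vector fields, then $\widehat M_j=M_{-j-r}$. We use the following form of a theorem of Chen and Dirks \cite[Theorem 1.4]{CD}, obtained from theirs by the Tate twist $(-r)$.

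\emph{If $M$ is pure of weight $w$ and equivariant for scaling, then $\widehat M$ underlies a pure Hodge module of weight $w+r$, with $F_p\widehat M_j=F_{p+j+r}M_{-j-r}$.}

For example, the transform of $\IC(\{0\})$ is $\IC(\gd^*)$. A vector of $\gr_p\widehat M_j$ contributes $y^{-p}t^j$ to $\ch(\widehat M)$. The same vector contributes $y^{-p-j-r}q^{j+r}=y^{-p}t^{j+r}$ to $\ch(M)$. Hence $\ch(M)=t^r\ch(\widehat M)$, and \eqref{chars} gives
\begin{equation}\label{fourier}
\loc_0(M)=\frac{(-1)^r\kappa(\widehat M)}{\det(1-q\,\Ad x)} .
\end{equation}

\subsection{}
Identify $\gd^*$ with $\gd$ by the Killing form, and identify the Cartan subalgebra of $\gd$ with $\h$ as a $W$--module. Over the regular elements of $\gd^*$, the Grothendieck resolution is a finite flat map $\mu:\widetilde\g_{\rm reg}\to\gd^*_{\rm reg}$ from a smooth variety. It is the quotient map for an action of $W$. For an irreducible representation $U$ of $W$, let $L_U$ be the local system $\Hom_W(U,\mu_*\Q)$ on the regular semisimple elements. It is absolutely irreducible.

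Let $\Spr$ be the Springer sheaf of $\gd$, with the action of $W$ used in \cite{AHR}. For an equivariant perverse sheaf $M$ on the nilpotent cone, put
$$
U(M)=\Hom(\Spr,M)\otimes{\rm sgn}.
$$
The sheaf supported at $0$ gives the trivial representation. For simple $M$ we use two facts.

\begin{enumerate}
\item[(S1)] If $M$ is a summand of $\Spr$, then $U(M)$ is irreducible and the Fourier transform of $M$ is $\IC(\gd^*,L_{U(M)})$ \cite{HK,AHJR}.
\item[(S2)] Otherwise $U(M)=0$. Each complex constituent of the Fourier transform is then supported on the closure of $\Gd\cdot(\mathfrak z(\mathfrak l)+\mathcal O')$. Here $\mathfrak l$ is a Levi subalgebra other than a Cartan subalgebra, and $\mathcal O'\subset\mathfrak l$ is a nilpotent orbit carrying a cuspidal local system \cite{lus84,mirkovic}.
\end{enumerate}

In (S2) the orbit $\mathcal O'$ is not regular. Indeed, Levi subgroups of the adjoint group $\Gd$ have connected centre. Their regular orbits thus carry only the trivial equivariant local system, which is not cuspidal. So in this case the support of the Fourier transform does not meet the open set $\gd^*_{\rm reg}$.

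\begin{Prop}\label{springer}
Let $\mathcal O\subset\gd$ be a nilpotent orbit of dimension $2a$. Let $M=\IC(\overline{\mathcal O},L)$, with $L$ irreducible and $\Gd\times\C^*$--equivariant. Then
$$
y^{-a}\,\loc_0(M)\Big|_{x=t^\rho}=\frac{F(U(M);q,t)}{\prod_{i=1}^n(1-qt^{e_i})} .
$$
\end{Prop}
\begin{proof}
Let $\C^*$ act on $\gd^*$ through $t\mapsto(t^\rho,t)$. This action fixes a regular nilpotent element and preserves a Kostant slice $S\subset\gd^*_{\rm reg}$ through it. We have $S\cong\h/W$ and $\mu^{-1}(S)\cong\h$, and the linear functions on $\h$ have weight $t$. By \eqref{principal}, the conormal bundle of $S$ is trivial with character $\sum_i\sum_{k=-e_i}^{e_i-1}t^{k+1}$.

Both $K^{\C^*}(\gd^*)$ and $K^{\C^*}(S)$ are freely generated over $\Z[t^{\pm1}]$ by the structure sheaf. Hence the value of $\kappa(\widehat M)$ at $x=t^\rho$ is the class of the derived restriction of $\mc(\widehat M)$ to $S$. In case (S2) this class is zero, and the claim follows from \eqref{fourier}.

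In case (S1) put $U=U(M)$. The Hodge module $\widehat M$ is pure of weight $2a+r$, and generically its local system is the absolutely irreducible $L_U$. So $\widehat M$ is $\IC(\gd^*,L_U)$ tensored with a rational Hodge structure of rank one and weight $2a$. That is, $\widehat M\cong\IC(\gd^*,L_U)(-a)$. By (H1) and (H2), on $\gd^*_{\rm reg}$ we have
$$
(-1)^r\mc(\widehat M)=y^a\sum_p(-y)^p\big[\Hom_W(U,\mu_*\Omega^p_{\widetilde\g_{\rm reg}})\big].
$$

The sheaves on the right are locally free. The restriction of $\Omega^1_{\widetilde\g_{\rm reg}}$ to $\mu^{-1}(S)$ is a $W$--equivariant extension of $\Omega^1_\h$ by the pullback of the conormal bundle of $S$. The class of a graded free $\C[S]$--module is its Hilbert series times $\prod_i(1-t^{e_i+1})$. Constant $p$--forms on $\h$ have weight $t^p$, and $yt=q$. Therefore \eqref{molien} gives
$$
(-1)^r\kappa(\widehat M)\Big|_{x=t^\rho}=y^a\,F(U;q,t)\prod_{i=1}^n\prod_{k=-e_i}^{e_i-1}(1-qt^k).
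$$
Substitute this in \eqref{fourier} and use \eqref{principal}. All factors of the denominator cancel except those with $k=e_i$.
\end{proof}

\subsection{}
We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{finite}, $\pi$ maps the irreducible variety $X_\l$ finitely onto the closure of a nilpotent orbit $\mathcal O$, of dimension $2\hght(\l)$. Hence
$$
M=\pi_*\IC(X_\l)=\IC(\overline{\mathcal O},L),
$$
where $L$ is the direct image of the constant sheaf under the finite covering $\pi^{-1}(\mathcal O)\to\mathcal O$. In particular $L$ has finite monodromy and type $(0,0)$.

By (H2) we have $\loc_o(\IC_\l)=\loc_0(M)$. Apply Proposition \ref{springer} to the irreducible summands of $L$, and then Theorem \ref{hodge}. This gives
$$
E(V_\l;q,t)=F(U(M);q,t)\Big/\prod_{i=1}^n(1-qt^{e_i}).
$$
Finally, \cite[Theorem 1.1]{AHR} states that $\Hom(\Spr,\pi_*\IC(X_\l))$ is the zero weight space of $V_\l$ tensored with the sign character. Thus $U(M)\otimes\C\cong V_\l^0$.
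\end{proof}

\subsection{}
Taking $t=q^k$ inserts a small character into Macdonald's constant term identity.

\begin{Cor}
Let $V_\l$ be small and $k\geq2$. Then
$$
\frac1{|W|}\Big[\chi_\l\prod_{\a\in R}\prod_{j=0}^{k-1}(1-q^je^\a)\Big]
=F(V_\l^0;q,q^k)\ \frac{\prod_{i=1}^n\prod_{j=2}^{k-1}(1-q^{ke_i+j})}{\prod_{j=1}^{k-1}(1-q^j)^n}.
$$
In particular Reeder's conjecture holds:
$$
\sum_p\dim\Hom_G(V_\l,\Lambda^p\g)\,u^p=F(V_\l^0;-u,u^2).
$$
\end{Cor}
\begin{proof}
The left side of the first identity is $E(V_\l;q,q^k)$ times its own value for $\l=0$. By \cite{ch1}, that value is $\prod_i\prod_{j=1}^{k-1}(1-q^{ke_i+j})/(1-q^j)$. Now apply Theorem \ref{main}. For the second identity take $k=2$ and $q=-u$, multiply by $(1+u)^n$, and use Weyl's integration formula.
\end{proof}

Next we return to the weights of \cite{ion}. Let $\l$ be a dominant sum of two orthogonal short roots that is not itself a root. It is shorter than twice any root, so $V_\l$ is small. Let $\eta$ be the number of unordered pairs of orthogonal short roots with sum $\l$, and let $h$ be the Coxeter number. Write $E(t)=E(V_\l)$ for the polynomial computed by Ion's height rule. It was observed in \cite{ion}, by inspection, that $\eta$ is always an exponent.

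\begin{Cor}\label{ioncor}
The number $\eta$ is an exponent of $\g$, and
$$
F(V_\l^0;q,t)=\frac{(1-q/t)\big(E(t)-qt^{2h-\eta}E(t^{-1})\big)}{(1-qt^{h-1})(1-qt^{h-\eta})}\prod_{i=1}^n(1-qt^{e_i}).
$$
Thus the height rule determines every bigraded multiplicity of $V_\l^0$ in $\Lambda\h\otimes\H_W$.
\end{Cor}
\begin{proof}
Put $D=(1-qt^{h-1})(1-qt^{h-\eta})$. The formulas of \cite[\S4]{ion} show that
$$
c_\l(q,t)=t^{\hght(\l)}(1-t^{-1})(1-t^{-\eta})/D .
$$
They also show that $D\,E(V_\l;q,t)$ is a polynomial in $q$ of degree at most two. By Theorem \ref{poles}, $h-\eta$ is an exponent, and hence so is $\eta$.

The quadratic polynomial equals $E(t)$ at $q=0$. It vanishes at $q=t$, where $\Delta$ is the Weyl density. Its coefficient of $q^2$ is $t^{2h-1-\eta}E(t^{-1})$, because $c_\gamma(q^{-1},t^{-1})=c_{-\gamma}(q,t)$. These three conditions determine it, and Theorem \ref{main} gives the formula.
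\end{proof}

\subsection{}
In the classical types $F(U;q,t)$ is given by hook formulas \cite{GNS}, so Theorem \ref{main} is completely explicit there. For instance, the small representations in type $B_n$ are $\Lambda^{2k}\C^{2n+1}$ for $0\leq k\leq n$. Their zero weight spaces correspond to the bipartitions $((n-k),(k))$, and we obtain
$$
E(\Lambda^{2k}\C^{2n+1};q,t)=\prod_{j=1}^k\frac{(1-t^{2n-2j+2})(t-qt^{2j-2})}{(1-t^{2j})(1-qt^{2n-2j+1})} .
$$
For $k=1$ this is $(1-q/t)(t+t^3+\dots+t^{2n-1})/(1-qt^{2n-1})$, in agreement with the formula for the adjoint representation in \cite{ion}.

\end{document}
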